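\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hq}{\mathbb H}
\newcommand{\dd}{\mathrm d}
\newcommand{\Sp}{\mathrm S}
\newcommand{\rp}{\mathbb R\mathrm P}
\newcommand{\cp}{\mathbb C\mathrm P}
\newcommand{\op}{\mathbb O\mathrm P}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\title[Symmetric R-spaces and Oh's conjecture]{Symmetric R-spaces and Oh's conjecture on Hamiltonian volume minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

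\begin{document}

\begin{abstract}
Oh conjectured in 1990 that a positively curved Einstein real form of a K\"ahler--Einstein manifold has the least volume in its Hamiltonian isotopy class. We disprove this. The real quadrics $(\Sp^p\times \Sp^p)/\Z_2$ are counterexamples for all $p\geq3$, and their volume can be reduced by a factor exponential in $p$. We also prove the conjecture for all quaternionic Grassmannians and for the Cayley plane, and show that products of real projective spaces and spheres minimize volume.
\end{abstract}

\maketitle

\section{Introduction}

A symmetric $R$-space $N$ is the fixed point set of an anti-holomorphic isometric involution of a Hermitian symmetric space $N_\C$ of compact type \cite{Tak84}. We always give $N_\C$ an invariant K\"ahler--Einstein metric. Then $N$ is a totally geodesic Lagrangian submanifold. Among these Lagrangians are
\[
\rp^n,\quad \Sp^n,\quad Q_{p,q}(\R),\quad \Gr_\R(p,p+q),\quad \Gr_\Hq(p,p+q),\quad \mathrm U(n),\quad \mathrm{SO}(n),\quad \op^2 .
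\]
Bimmermann \cite{Bim25} determined how large a neighborhood of $N$ is: $N$ has a dense Weinstein neighborhood, whose capacities are given by the systole of $N$. In this article we ask how small $N$ itself can be made, that is, we study
\[
\cV(N):=\inf\{\vol(\phi(N))\mid \phi\in\mathrm{Ham}(N_\C)\}.
\]
One calls $N$ \emph{Hamiltonian volume minimizing} if $\cV(N)=\vol(N)$. It is \emph{Hamiltonian stable} if the second variation of its volume is non-negative along Hamiltonian deformations.

\subsection*{Oh's conjecture}
Kleiner and Oh proved that $\rp^n\subset\cp^n$ is Hamiltonian volume minimizing \cite{Oh90}. This result and a study of the second variation led to the following conjecture (see also \cite{IOS03,IST13}).

\begin{conjecture}[Oh \cite{Oh90}]
Let $N$ be the fixed point set of an anti-holomorphic isometric involution of a K\"ahler--Einstein manifold. If $N$ is a compact Einstein manifold of positive Ricci curvature, then $N$ is Hamiltonian volume minimizing.
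\end{conjecture}

For Hermitian $N\subset N\times N$ this follows from Wirtinger's inequality, after reversing the complex structure of one factor. The spheres $\Sp^n\subset Q_n(\C)$ were treated by Gluck, Morgan and Ziller for even $n\geq 4$ \cite{GMZ89} and by Iriyeh, Sakai and Tasaki in general \cite{IST13}. The product of two equators in $\Sp^2\times\Sp^2$ is also minimizing \cite{IOS03}. We know of no other irreducible case in which the conjecture had been decided. The Hamiltonian stable symmetric $R$-spaces are listed in \cite{AO03}. Hamiltonian stable Lagrangians that fail to minimize were found by Viterbo \cite{Vit00} and by Iriyeh and Ono \cite{IO16}, but these are non-minimal tori and are not real forms.

\subsection*{Counterexamples}
The real quadric $Q_{p,q}:=Q_{p,q}(\R)\subset Q_{p+q}(\C)$ is the product of the unit spheres $\Sp^p\times\Sp^q$, divided by the diagonal antipodal map. In particular $Q_{0,n}=\Sp^n$.

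\begin{theorem}\label{thm:quadrics}
Let $1\leq p\leq q$ and $n=p+q$. For all integers $a,b\geq0$ with $a+b=p-1$,
\begin{equation}\label{eq:main}
\cV(Q_{p,q})\leq \vol(Q_{a,n-a})+\vol(Q_{b,n-b}).
\end{equation}
If $(p,q)\notin\{(1,1),(1,2),(2,2)\}$, then $Q_{p,q}$ is not Hamiltonian volume minimizing.
\end{theorem}

For $p\geq2$ the quadric $Q_{p,p}$ is Einstein with positive Ricci curvature, and it is Hamiltonian stable.

\begin{corollary}\label{cor:oh}
Oh's conjecture fails for $Q_{p,p}\subset Q_{2p}(\C)$ for every $p\geq3$. Moreover, there is a constant $C$ such that
\[
\cV(Q_{p,p})\leq C\left(\tfrac{16}{27}\right)^{p/4}\vol(Q_{p,p})\qquad\text{for all }p\geq 3.
\]
\end{corollary}

The first of these counterexamples is the group $Q_{3,3}=\mathrm{SO}(4)$. The construction is suggested by the picture in \cite{Bim25}. The boundary of the maximal Weinstein neighborhood collapses onto a subset of higher codimension. Hence the graph of an exact form can shed volume where it is pressed against this boundary. The same idea applies to the unitary groups, which are Hamiltonian stable but not Einstein.

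\begin{theorem}\label{thm:unitary}
For $n\geq2$, the real form $\mathrm U(n)\subset\Gr_\C(n,2n)$ satisfies
\[
\cV(\mathrm U(n))\leq\sqrt{\frac{2n^2}{\pi(n^2-1)}}\,\vol(\mathrm U(n))<\vol(\mathrm U(n)).
\]
\end{theorem}

\subsection*{Simply connected $R$-spaces}
None of the counterexamples is simply connected. For simply connected spaces we prove the conjecture in the following cases, in a stronger form.

\begin{theorem}\label{thm:calibrated}
Let $N\subset N_\C$ be one of the real forms
\[
\Gr_\Hq(p,p+q)\subset\Gr_\C(2p,2p+2q),\qquad \op^2\subset E_6/\mathrm{Spin}(10)\cdot\mathrm U(1).
\]
Then $\vol(L)\geq\vol(N)$ for every closed oriented immersed Lagrangian $L$ that is homologous to $N$ over $\R$. In particular, $N$ is Hamiltonian volume minimizing.
\end{theorem}

Together with the earlier results and the classification of symmetric $R$-spaces, this gives:

\begin{corollary}\label{cor:sc}
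Oh's conjecture holds for every indecomposable simply connected symmetric $R$-space, with the possible exception of the groups $\mathrm{Sp}(n)$, $n\geq2$.
\end{corollary}

\subsection*{Products}
The minimizing property does not obviously pass to products, since a Hamiltonian diffeomorphism may mix the factors. It does so for the two classical examples.

\begin{theorem}\label{thm:products}
Any finite product of real forms $\rp^{n}\subset\cp^{n}$ and $\Sp^{n}\subset Q_{n}(\C)$, of arbitrary dimensions, is Hamiltonian volume minimizing. In particular, so is the product of $k$ equators in $(\Sp^2)^k$.
\end{theorem}

For two equators this is the theorem of \cite{IOS03}.

\subsection*{What remains open}
We do not obtain a complete classification. The undecided spaces, which include the real Grassmannians of rank at least two, are listed in Appendix~\ref{app}. We also do not determine $\cV(Q_{p,q})$ exactly; a lower bound is $\vol(\Sp^{p+q})$, by \cite{IST13}. Oh's separate conjecture on the Clifford torus is not addressed here.

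\subsection*{Outline}
Section~\ref{sec:prelim} collects what we need about Lagrangian planes and real quadrics. The counterexamples are constructed in Section~\ref{sec:squeeze}. Theorem~\ref{thm:calibrated} is proved in Section~\ref{sec:calib} and Theorem~\ref{thm:products} in Section~\ref{sec:products}. These three sections are independent of each other.

\section{Real forms}\label{sec:prelim}

We write $N_\C=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o\in N$. The real form $N$ is an orbit of a subgroup of $G$. Integrals over compact groups, spheres and Grassmannians that are written with $\mathbb E$ refer to the invariant probability measure.

\subsection{Lagrangian planes}
Let $V$ be a Hermitian vector space of complex dimension $n$, with a fixed unitary basis. An orthonormal basis $X_1,\dots,X_n$ of a Lagrangian plane $T\subset V$ is again a unitary basis of $V$. If $u$ is the matrix with these columns, we put
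\[
S_T:=uu^{\mathsf T}=\sum_i X_i\otimes X_i\in \mathrm{Sym}^2V .
\]
This is a symmetric unitary matrix that depends only on $T$. The map $v\mapsto S_T\bar v$ is the reflection in $T$, and $S_{kT}=kS_Tk^{\mathsf T}$ for unitary $k$.

For a linear map $P\colon T\to W$ of Euclidean spaces, let $J(P):=\sqrt{\det(PP^*)}$ be its Jacobian. The inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:amgm}
J(P)\leq\left(\frac{\|P\|^2}{\dim_\R W}\right)^{\frac12\dim_\R W},
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:planes}
Let $T\subset V$ be a Lagrangian plane.
\begin{itemize}
\item[(a)] If $T'$ is Lagrangian, the orthogonal projection $T\to T'^\perp$ has Jacobian $2^{-n}|\det(1-S_T\bar S_{T'})|$.
\item[(b)] Let $n=2d$ and let $W\subset V$ be a complex subspace of dimension $d$. Write $S_T=\left(\begin{smallmatrix}A&B\\B^{\mathsf T}&D\end{smallmatrix}\right)$ with respect to $W\oplus W^\perp$. The orthogonal projection $T\to W$ has Jacobian $2^{-d}|\det B|$.
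\end{itemize}
\end{lemma}

\begin{proof}
In (a) the projection has the matrix $\mathrm{Im}(u'^{-1}u)$, and $2i\,\mathrm{Im}(u'^{-1}u)=u'^{-1}(S_T-S_{T'})\bar u$.

In (b) the operator $PP^*$ is $w\mapsto\frac12(w+A\bar w)$. Its eigenvalues are $\frac12(1\pm a_j)$, where the $a_j$ are the singular values of the symmetric matrix $A$. Hence $J(P)^2=4^{-d}\det(1-AA^*)=4^{-d}|\det B|^2$.
\end{proof}

\subsection{Hamiltonian deformations}
An isotopy $\iota_s\colon L\to N_\C$ of closed Lagrangian embeddings is \emph{exact} if the forms $\iota_s^*\omega(\partial_s\iota_s,\cdot)$ are exact on $L$. The images of an exact isotopy are Hamiltonian isotopic.

Let $L$ be a minimal Lagrangian and let $\kappa$ be the Einstein constant of $N_\C$. By \cite{Oh90}, the second variation of $\vol(L)$ along the flow of a Hamiltonian whose restriction to $L$ is $h$ equals
\begin{equation}\label{eq:second}
\int_L (\Delta h)^2-\kappa\,|\nabla h|^2 .
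\end{equation}

\subsection{Real quadrics}\label{sec:quadrics}
Every point of $Q_n(\C)=\{[z]\in\cp^{n+1}\mid \sum z_j^2=0\}$ has the form $[x+iy]$ with $x,y\in\R^{n+2}$ orthonormal. So $Q_n(\C)$ is the space of oriented planes in $\R^{n+2}$. We use the metric for which $(x,y)\mapsto[x+iy]$ is a Riemannian submersion. The K\"ahler form then pulls back to $\sum\dd x_j\wedge\dd y_j$, and $\kappa=n$. For $\R^{n+2}=\R^{p+1}\oplus\R^{q+1}$ we have
\[
Q_{p,q}=\{[x+iw]\mid x\in\Sp^p\subset\R^{p+1},\ w\in\Sp^q\subset\R^{q+1}\}.
\]
With $n$ fixed, put
\[
v_k:=\vol(Q_{k,n-k})=\tfrac12\vol(\Sp^k)\vol(\Sp^{n-k})=\frac{2\pi^{(n+2)/2}}{\Gamma(\frac{k+1}2)\,\Gamma(\frac{n-k+1}2)} .
\]
As $\log\Gamma$ is convex, $v_k$ increases for $0\leq k\leq n/2$. Moreover
\begin{equation}\label{eq:rec}
v_{k+2}=\frac{n-k-1}{k+1}\,v_k .
\end{equation}

\section{Squeezing real forms}\label{sec:squeeze}

The proof of Theorem~\ref{thm:quadrics} has four steps:
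\begin{enumerate}
\item a description of the Lagrangian graphs over the first factor of $Q_{p,q}$,
\item a degeneration of these graphs to a union of two other real quadrics,
\item a comparison of volumes,
\item a perturbation that breaks a tie occurring for $Q_{3,3}$.
\end{enumerate}
The unitary groups are treated at the end of the section.

\subsection{Graphs}
Let $f$ be a smooth even function on $\Sp^p$ with $|\nabla f|<1$. Define
\[
L_f:=\Big\{\big[x+i\big(\nabla f(x)+\sqrt{1-|\nabla f(x)|^2}\;w\big)\big]\ \Big|\ x\in\Sp^p,\ w\in\Sp^q\Big\}.
\]

\begin{lemma}\label{lem:graphs}
The set $L_f$ is an embedded Lagrangian, Hamiltonian isotopic to $L_0=Q_{p,q}$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ put $y=s\nabla f+\sqrt{1-s^2|\nabla f|^2}\,w$ and $\iota_s(x,w)=[x+iy]$. The vectors $x,y$ are orthonormal. Since $f$ is even, $\iota_s$ descends to $(\Sp^p\times\Sp^q)/\Z_2$.

Note that $y\notin\R^{p+1}$. So the plane spanned by $x$ and $y$ meets $\R^{p+1}$ exactly in $\R x$. The oriented plane therefore determines $\pm(x,y)$, and $\iota_s$ is injective on the quotient. A tangent vector in the kernel of $\dd\iota_s$ satisfies $(\dot x,\dot y)=c\,(-y,x)$ for some $c\in\R$. As $\dot x\in\R^{p+1}$, this forces $c=0$, and then $\dot x=\dot w=0$. Thus $\iota_s$ is an embedding.

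Finally, the pullback of the K\"ahler form to $[0,1]\times\Sp^p\times\Sp^q$ is
\[
-\dd(y\cdot\dd x)=-\dd(s\,\dd f)=-\dd s\wedge\dd f .
\]
Hence $\iota_s$ is an exact Lagrangian isotopy.
\end{proof}

\subsection{The degeneration}
Split $\R^{p+1}=\R^{a+1}\oplus\R^{b+1}$, with unit spheres $\Sp^a$ and $\Sp^b$. For $(t,\alpha)\in[0,\frac\pi2]^2$ and $(u,v,w)\in\Sp^a\times\Sp^b\times\Sp^q$ put
\begin{gather*}
x=\cos t\,u+\sin t\,v,\qquad \tau=-\sin t\,u+\cos t\,v,\\
\Psi(t,\alpha,u,v,w):=[x+i(\sin\alpha\,\tau+\cos\alpha\,w)] .
\end{gather*}
This smooth map behaves as follows over the four sides of the square.
\begin{itemize}
\item The side $\alpha=0$ parametrizes $Q_{p,q}$.
\item The side $t=0$ parametrizes $\Lambda_a:=\{[u+iy]\mid u\in\Sp^a,\ y\perp\R^{a+1},\ |y|=1\}$, a copy of $Q_{a,n-a}$.
\item The side $t=\frac\pi2$ parametrizes $\Lambda_b':=\{[v+iy]\mid v\in\Sp^b,\ y\perp\R^{b+1},\ |y|=1\}$, a copy of $Q_{b,n-b}$.
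\item On the side $\alpha=\frac\pi2$ we have $x+i\tau=e^{-it}(u+iv)$. So $\Psi=[u+iv]$ does not depend on $t$.
\end{itemize}
The first three parametrizations are two-to-one almost everywhere. The fourth side collapses onto $\Lambda_a\cap\Lambda'_b=\{[u+iv]\}$, which has dimension $a+b$. We now push the first side across the square onto the other three.

\begin{proposition}\label{prop:squeeze}
For every Hamiltonian diffeomorphism $\psi$ of $Q_n(\C)$,
\[
\cV(Q_{p,q})\leq\vol(\psi(\Lambda_a))+\vol(\psi(\Lambda'_b)).
\]
\end{proposition}

\begin{proof}
For small $\varepsilon>0$ choose a smooth function $\alpha_\varepsilon$ on $[0,\frac\pi2]$ that vanishes near both endpoints, is non-decreasing on $[0,\varepsilon]$, equals $\frac\pi2-\varepsilon$ on $[\varepsilon,\frac\pi2-\varepsilon]$, and is non-increasing on $[\frac\pi2-\varepsilon,\frac\pi2]$. Define
\[
f_\varepsilon(\cos t\,u+\sin t\,v):=\int_0^t\sin\alpha_\varepsilon(t')\,\dd t' .
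\]
This function is even. It is smooth because it is locally constant near $\Sp^a\cup\Sp^b$. Its gradient is $\sin\alpha_\varepsilon(t)\,\tau$. So Lemma~\ref{lem:graphs} applies, and $L_{f_\varepsilon}$ is the image under $\Psi$ of the part lying over the graph of $\alpha_\varepsilon$. This parametrization is again two-to-one almost everywhere.

For a vector $\zeta$ tangent to the square at a point $c$, put
\[
\Theta_c(\zeta):=\frac12\int_{\Sp^a\times\Sp^b\times\Sp^q}\big|\dd(\psi\circ\Psi)(\zeta\wedge\nu)\big|,
\]
where $\nu$ is a unit tangent $(n-1)$-vector of the product of spheres. Then $\Theta_c$ is a seminorm that depends continuously on $c$. By the area formula and the triangle inequality,
\[
\vol(\psi(L_{f_\varepsilon}))\leq\int_0^{\pi/2}\Theta_{(t,\alpha_\varepsilon(t))}(\partial_t)\,\dd t+\int_0^{\pi/2}\Theta_{(t,\alpha_\varepsilon(t))}(\partial_\alpha)\,|\alpha_\varepsilon'(t)|\,\dd t .
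\]
The first integral tends to $0$ with $\varepsilon$, because $\Theta_{(t,\pi/2)}(\partial_t)=0$. The second integrand vanishes outside the two intervals of length $\varepsilon$, on which $\alpha_\varepsilon$ is monotone. So the second integral tends to
\[
\int_0^{\pi/2}\Theta_{(0,\alpha)}(\partial_\alpha)\,\dd\alpha+\int_0^{\pi/2}\Theta_{(\pi/2,\alpha)}(\partial_\alpha)\,\dd\alpha=\vol(\psi(\Lambda_a))+\vol(\psi(\Lambda'_b)).\qedhere
\]
\end{proof}

Taking $\psi=\mathrm{id}$ proves \eqref{eq:main}, that is, $\cV(Q_{p,q})\leq v_a+v_b$.

\subsection{Comparing volumes}

\begin{lemma}\label{lem:volumes}
Let $1\leq p\leq q$ and $(p,q)\notin\{(1,1),(1,2),(2,2),(3,3)\}$. Then $v_a+v_b<v_p$ for some $a,b\geq0$ with $a+b=p-1$.
\end{lemma}

\begin{proof}
Suppose first that $p\geq3$, and take $a=1$, $b=p-2$. By \eqref{eq:rec} we have $v_{p-2}=\frac{p-1}{q+1}v_p$ and $v_p\geq v_3=\frac{n-2}2v_1$. Since $n-2\geq q+1$,
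\begin{equation}\label{eq:compare}
v_1+v_{p-2}\leq\Big(\frac2{n-2}+\frac{p-1}{q+1}\Big)v_p\leq\frac{p+1}{q+1}\,v_p\leq v_p .
\end{equation}
Equality in the last two steps forces $p=q=3$.

For $p\leq2$ consider $r_n:=v_1/v_0=\pi\vol(\Sp^{n-1})/\vol(\Sp^n)$. It satisfies
\[
r_3=2,\qquad r_4=\tfrac{3\pi}4,\qquad r_{n+2}=\tfrac{n+1}n\,r_n .
\]
Thus $r_5=\frac83$ and $r_6=\frac{15\pi}{16}$. By induction, $r_n>2$ for $n\geq4$ and $r_n<n-2$ for $n\geq5$. If $p=1$ and $q\geq3$, we get $2v_0<v_1$. If $p=2$ and $q\geq3$, we get $v_0+v_1<(n-1)v_0=v_2$.
\end{proof}

For example, if $p=q=4$, then $v_1+v_2=\big(\frac{3\pi}{32}+\frac35\big)v_4<0.9\,v_4$.

\subsection{The group $\mathrm{SO}(4)$}
Let $p=q=3$ and $a=b=1$. Now \eqref{eq:compare} is an equality, $2v_1=v_3$. By Proposition~\ref{prop:squeeze} it suffices to find a Hamiltonian diffeomorphism that fixes $\Lambda_1'$ and decreases the volume of $\Lambda_1$.

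Let $\theta$ be the angle on the first factor of $\Lambda_1\cong(\Sp^1\times\Sp^5)/\Z_2$, and let $h=\cos2\theta$. This is an eigenfunction with eigenvalue $4$, and $\kappa=6$. So the second variation \eqref{eq:second} equals $-8\int h^2<0$.

The intersection $\Lambda_1\cap\Lambda_1'$ is a submanifold of codimension four in $\Lambda_1$. Let $r$ be the distance to it. Choose a smooth function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and put $\chi_\delta=\chi(\log r/\log\delta)$ for small $\delta>0$. Then $\chi_\delta$ vanishes near $\Lambda_1\cap\Lambda_1'$, and
\[
\int_{\Lambda_1}|\nabla\chi_\delta|^2+|\nabla^2\chi_\delta|^2\leq\frac{C}{(\log\delta)^2}\int_{\delta^2}^{\delta}r^{-4}\,r^3\,\dd r=\frac C{|\log\delta|} .
\]
Hence $\chi_\delta h\to h$ in $W^{2,2}$, and \eqref{eq:second} is negative on $\chi_\delta h$ for small $\delta$. Extend $\chi_\delta h$ to a Hamiltonian whose support is disjoint from $\Lambda_1'$. Since $\Lambda_1$ is minimal, the flow of this Hamiltonian for a short time is the required diffeomorphism. This completes the proof of Theorem~\ref{thm:quadrics}.

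\begin{proof}[Proof of Corollary~\ref{cor:oh}]
Only the estimate remains to be shown. Let $n=2p$ and choose $a+b=p-1$ with $|a-b|\leq1$. Stirling's formula gives $\vol(\Sp^m)\sim\sqrt2\,(2\pi e/m)^{m/2}$. Up to bounded factors, both $v_a/v_p$ and $v_b/v_p$ are therefore equal to
\[
\frac{p^{p}}{(p/2)^{p/4}\,(3p/2)^{3p/4}}=\Big(\frac{16}{27}\Big)^{p/4}.\qedhere
\]
\end{proof}

\subsection{Unitary groups}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
We identify an $n\times n$ matrix $Z$ with its graph in $\Gr_\C(n,2n)$. In this chart the Hermitian metric is $\tr\big((1+ZZ^*)^{-1}\dd Z\,(1+Z^*Z)^{-1}\dd Z^*\big)$, and the real form consists of the unitary matrices.

Consider $Z=e^{s+i\theta}U$ with $U\in\mathrm{SU}(n)$. Here $Z$ determines $\theta$ modulo $2\pi/n$. The elements of $\mathfrak{su}(n)$ are traceless and have real inner products with each other. So the Riemannian metric and the K\"ahler form pull back to
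\[
\frac{n(\dd s^2+\dd\theta^2)+\|\dd U\|^2}{4\cosh^2s}\qquad\text{and}\qquad \frac n4\,\dd(\tanh s\,\dd\theta).
\]
Let $g$ be a smooth function with $g(\theta+\frac\pi n)=-g(\theta)$. The sets $L_{\lambda g}:=\{s=\lambda g(\theta)\}$, $\lambda\in[0,1]$, form an isotopy of embedded Lagrangians starting at $\mathrm U(n)$. It is exact, because $\tanh(\lambda g)$ has mean zero over the period $2\pi/n$. As $\dim\mathrm U(n)=n^2$,
\[
\frac{\vol(L_g)}{\vol(\mathrm U(n))}=\frac n{2\pi}\int_0^{2\pi/n}\frac{\sqrt{1+g'^2}}{\cosh^{n^2}g}\,\dd\theta\leq\frac n{2\pi}\int_0^{2\pi/n}\frac{1+|g'|}{\cosh^{n^2}g}\,\dd\theta .
\]
Let $g$ equal $\pm R$ except on two short intervals per period, on which it is monotone. As $R\to\infty$ and the intervals shrink, the right-hand side tends to $\frac n\pi I_{n^2}$, where $I_m:=\int_\R\cosh^{-m}s\,\dd s$. The numbers $I_m$ decrease and satisfy Wallis' relation $I_mI_{m-1}=2\pi/(m-1)$. Hence $I_{n^2}\leq\sqrt{2\pi/(n^2-1)}$, which is the claimed bound. For $n\geq 2$ the resulting factor is at most $\sqrt{8/(3\pi)}<1$.
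\end{proof}

\section{Calibrating Lagrangians}\label{sec:calib}

Averaging over the isotropy group is a classical source of calibrations on symmetric spaces; see \cite{Ber72,GMZ89,Le93}. We use averaged forms too, but we only need to estimate them on Lagrangian planes. This restriction is what makes the estimates below sharp.

\subsection{A criterion}
Suppose that $V=T_oN_\C$ has complex dimension $2d$. For a complex subspace $W\subset V$ of dimension $d$, let $\omega_W$ be the pullback of the oriented volume form of $W$ under the orthogonal projection. For an oriented real $2d$-plane $T$, the number $|\omega_W(T)|$ is the Jacobian of the projection $T\to W$.

\begin{lemma}\label{lem:criterion}
Let $N$ be oriented. Suppose that there are a subspace $W$ as above and $c>0$ such that
\begin{itemize}
\item[(i)] $\mathbb E_{k\in K}|\omega_{kW}(T)|\leq c$ for all Lagrangian planes $T$, with equality for $T=T_oN$;
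\item[(ii)] the function $k\mapsto\omega_{kW}(T_oN)$ does not change sign.
\end{itemize}
Then $\vol(L)\geq\vol(N)$ for every closed oriented immersed Lagrangian $L$ homologous to $N$ over $\R$.
\end{lemma}

\begin{proof}
The form $\Omega:=\mathbb E_{k\in K}\,\omega_{kW}$ is $K$-invariant. It extends to a $G$-invariant form, which is closed because $N_\C$ is symmetric. By (i), $|\Omega(T)|\leq c$ on all Lagrangian tangent planes. By (i), (ii) and homogeneity, $\Omega|_N=\pm c\,\dd\!\vol_N$. Hence
\[
c\vol(L)\geq\Big|\int_L\Omega\Big|=\Big|\int_N\Omega\Big|=c\vol(N).\qedhere
\]
\end{proof}

\subsection{Quaternionic Grassmannians}
Put $m=2q$. We regard $\Hq^p=\C^{2p}$ and $\Hq^q=\C^m$ as right $\Hq$-modules. Then
\[
V=\Hom_\C(\C^{2p},\C^m),\qquad T_oN=\Hom_\Hq(\Hq^p,\Hq^q),
\]
with the Hilbert--Schmidt norm. For a unitary $p$-frame $e_1,\dots,e_p$ in $\C^{2p}$, let $W$ consist of the maps that vanish on the orthogonal complement of the frame. The projection $V\to W\cong(\C^m)^p$ is
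\[
X\longmapsto(Xe_1,\dots,Xe_p).
\]
Averaging over $K$ amounts to choosing $e_{j+1}$ uniformly in the unit sphere of $U_j:=\{e_1,\dots,e_j\}^\perp$, successively for $j=0,\dots,p-1$.

\medskip\noindent\emph{The upper bound.}
Let $T$ be Lagrangian. Put
\[
T_j:=\{X\in T\mid Xe_1=\dots=Xe_j=0\},\qquad P_j\colon T_j\to\C^m,\quad X\mapsto Xe_{j+1}.
\]
Writing the projection $T\to W$ in block triangular form gives
\begin{equation}\label{eq:factor}
|\omega_W(T)|=\prod_{j=0}^{p-1}J(P_j).
\end{equation}
Fix $e_1,\dots,e_j$. If one of $P_0,\dots,P_{j-1}$ is not surjective, the product vanishes. Otherwise $\dim_\R T_j=2m(p-j)$. In that case choose an orthonormal basis $(X_i)$ of $T_j$ and consider the Hermitian operator
\[
H:=\frac1m\sum_iX_i^*X_i\qquad\text{on }U_j .
\]
It is non-negative and has trace $2(p-j)$.

Here we use the Lagrangian condition. Since $T_j$ is isotropic, the $X_i$ are orthonormal for the \emph{Hermitian} product of $V$. Let $e\in U_j$ be a unit vector and $f_1,\dots,f_m$ a unitary basis of $\C^m$. Bessel's inequality yields
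\[
m\,\langle He,e\rangle=\sum_{l=1}^m\sum_i|\langle X_i,f_le^*\rangle|^2\leq m .
\]
So $0\leq H\leq1$, and $H$ is a convex combination of orthogonal projections of complex rank $2(p-j)$.

We have $\|P_j\|^2=m\langle He_{j+1},e_{j+1}\rangle$. Thus \eqref{eq:amgm} gives $J(P_j)\leq\big(\frac12\langle He_{j+1},e_{j+1}\rangle\big)^m$. The average of the right-hand side over $e_{j+1}$ is a convex, unitarily invariant function of $H$. Therefore
\begin{equation}\label{eq:step}
\mathbb E_{e_{j+1}}J(P_j)\leq c_j:=\mathbb E_{e}\big(\tfrac12|\Pi e|^2\big)^m,
\end{equation}
where $e$ ranges over the unit sphere of $\C^{2p-j}$ and $\Pi$ is any orthogonal projection of rank $2(p-j)$. The constant $c_j$ does not depend on $e_1,\dots,e_j$. Integrating \eqref{eq:factor} over $e_p,e_{p-1},\dots,e_1$ in this order, we obtain
\[
\mathbb E|\omega_W(T)|\leq c:=c_0\cdots c_{p-1}.
\]

\medskip\noindent\emph{Equality.}
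Let $T=T_oN$. Almost surely $e_1,\dots,e_j$ are independent over $\Hq$. The orthogonal complement $U_j'\subset U_j$ of their quaternionic span then has complex dimension $2(p-j)$, and $T_j=\Hom_\Hq(U_j',\Hq^q)$. Let $e'$ be the projection of $e_{j+1}$ to $U_j'$, so that $P_jX=Xe'$.

The orthogonal complement of $\ker P_j$ consists of the maps that vanish on $(e'\Hq)^\perp$. These satisfy $|Xe'|^2=\frac12|e'|^2\|X\|^2$. Hence $J(P_j)=(\frac12|e'|^2)^m$, and \eqref{eq:step} is an equality. This proves (i).

\medskip\noindent\emph{The sign.}
On $T_oN$ the projection is right multiplication of quaternionic $q\times p$ matrices by the quaternionic $p\times p$ matrix with columns $e_1,\dots,e_p$. Its real determinant is non-negative, since $\mathrm{GL}_p(\Hq)$ is connected. The identification $W\cong(\C^m)^p$ is complex linear and so preserves orientations. This proves (ii).

\subsection{The Cayley plane}
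Here $V=\C^{16}$ is a half-spin representation of $\mathrm{Spin}(10)$, and $\mathrm U(1)$ acts by scalars. The plane $T_oN$ is invariant under the stabilizer $\mathrm{Spin}(9)$ of a unit vector $e\in\R^{10}$. We use the following standard facts (cf.\ \cite{Ada96}).
\begin{itemize}
\item $V$ is irreducible under $\mathrm{Spin}(9)$.
\item $\mathrm{Sym}^2V=\C^{10}\oplus V_{126}$, where $\C^{10}$ is the vector representation and $V_{126}$ is irreducible of dimension $126$.
\item The rotations of an oriented plane $\Pi\subset\R^{10}$ split $V$ into two weight spaces $W_\Pi\oplus W_\Pi^\perp$ of opposite weights. They are the half-spin representations of the group $\mathrm{Spin}(8)$ fixing $\Pi$. Both remain irreducible under the stabilizer $\mathrm{Spin}(7)$ of a further vector.
\end{itemize}
We apply Lemma~\ref{lem:criterion} to $W=W_\Pi$. Averaging over $K$ amounts to averaging over $\Pi$.

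For $S\in\mathrm{Sym}^2V$ let $S^\Pi$ be its component of weight zero under the rotations of $\Pi$. In the notation of Lemma~\ref{lem:planes}(b), this is the off-diagonal part, so $\|S^\Pi\|^2=2\|B\|^2$. The weight zero space has dimension $64$. It is the sum of $\Pi^\perp\otimes\C\subset\C^{10}$ and a $56$-dimensional subspace of $V_{126}$.

\medskip\noindent\emph{The upper bound.}
Let $T$ be Lagrangian. Lemma~\ref{lem:planes}(b) and the inequality of arithmetic and geometric means give
\begin{equation}\label{eq:cayley}
|\omega_{W_\Pi}(T)|=2^{-8}|\det B|\leq2^{-8}\Big(\frac{\|S_T^\Pi\|^2}{16}\Big)^4,
\end{equation}
with equality if $B$ is a multiple of a unitary matrix. As $\|S_T\|^2=16$, we can write $\frac14S_T=\sqrt\mu\,s_1+\sqrt{1-\mu}\,s_2$ with $\mu\in[0,1]$ and unit vectors $s_1\in\C^{10}$, $s_2\in V_{126}$. Taking the weight zero component preserves these two orthogonal summands. By convexity,
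\[
\Big(\frac{\|S_T^\Pi\|^2}{16}\Big)^4=\big(\mu\|s_1^\Pi\|^2+(1-\mu)\|s_2^\Pi\|^2\big)^4\leq\mu\|s_1^\Pi\|^8+(1-\mu)\|s_2^\Pi\|^8 .
\]
For the second term, Schur's lemma gives
\[
\mathbb E\|s_2^\Pi\|^8\leq\mathbb E\|s_2^\Pi\|^2=\frac{56}{126}<\frac12 .
\]
For the first term, note that $\|e^\Pi\|^2$ is the squared length of the projection of a real unit vector to a random $8$-plane in $\R^{10}$. It has density $4\rho^3$ on $[0,1]$, so $\mathbb E\|e^\Pi\|^8=\frac12$. Writing $s_1=x+iy$ with $x,y$ real, we have $\|s_1^\Pi\|^2=\|x^\Pi\|^2+\|y^\Pi\|^2$ and $\|x\|^2+\|y\|^2=1$. Convexity now gives $\mathbb E\|s_1^\Pi\|^8\leq\frac12$. Altogether,
\[
\mathbb E|\omega_{W_\Pi}(T)|\leq c:=2^{-9}.
\]

\medskip\noindent\emph{Equality and the sign.}
Let $T=T_oN$. The tensor $S_T$ is $\mathrm{Spin}(9)$-invariant. By irreducibility, the invariant tensors form at most a line, which must be $\C e\subset\C^{10}$. Hence $\frac14S_T$ is $e$ times a phase.

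If $e\notin\Pi$, the block $B$ is equivariant under the group $\mathrm{Spin}(7)$ fixing $\Pi$ and $e$. By Schur's lemma it is a multiple of a unitary matrix. So \eqref{eq:cayley} is an equality:
\[
|\omega_{W_\Pi}(T_oN)|=2^{-8}\|e^\Pi\|^8 .
\]
The average is $2^{-9}$, which proves (i). The function vanishes only when $e\in\Pi$. This is a condition of codimension eight in the connected Grassmannian of oriented planes, so its complement is connected. This proves (ii) and completes the proof of Theorem~\ref{thm:calibrated}.

\begin{proof}[Proof of Corollary~\ref{cor:sc}]
By \cite{Tak84} (see also the tables in \cite{Bim25}), the indecomposable simply connected symmetric $R$-spaces are the irreducible Hermitian symmetric spaces of compact type, the spheres, the quaternionic Grassmannians, $\op^2$ and the groups $\mathrm{Sp}(n)$. Here $\mathrm{Sp}(1)=\Sp^3$. The first two families were discussed in the introduction, and the next two are covered by Theorem~\ref{thm:calibrated}.
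\end{proof}

\section{Products}\label{sec:products}

We follow the strategy of Kleiner and Oh, as used in \cite{IOS03,IST13}, and combine Floer homology with integral geometry. The new ingredient is an angle inequality that is stable under products.

\subsection{The angle function}
By a \emph{contraction} we mean a complex symmetric matrix of operator norm at most one. Put $S_N:=S_{T_oN}$ and define, for contractions $S$,
\[
F_N(S):=\mathbb E_{k\in K}\big|\det\big(1-S\,\overline{kS_Nk^{\mathsf T}}\big)\big| .
\]
We call $N$ \emph{extremal} if $F_N(S)\leq F_N(S_N)$ for all contractions $S$.

\begin{lemma}\label{lem:factors}
The real forms $\rp^n\subset\cp^n$ and $\Sp^n\subset Q_n(\C)$ are extremal.
\end{lemma}

\begin{proof}
For $\cp^n$ the group $K$ acts as $\mathrm U(n)$, so $F_N$ is constant on symmetric unitary matrices. Any contraction has the form $u\,\mathrm{diag}(\lambda_1,\dots,\lambda_n)\,u^{\mathsf T}$ with $u$ unitary and $|\lambda_j|\leq1$. The function $F_N$ is subharmonic in each $\lambda_j$, and the claim follows from the maximum principle.

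For $Q_n(\C)$ the group $K$ acts as $\mathrm{SO}(n)\cdot\mathrm U(1)$, and $S_N=1$ in a suitable basis. If $\lambda_j$ are the eigenvalues of $S$, then H\"older's inequality and subharmonicity give
\[
F_N(S)=\mathbb E_\theta\prod_j|1-e^{i\theta}\lambda_j|\leq\prod_j\big(\mathbb E_\theta|1-e^{i\theta}\lambda_j|^n\big)^{1/n}\leq\mathbb E_\theta|1-e^{i\theta}|^n=F_N(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:product}
If $N_1$ and $N_2$ are extremal, then so is $N_1\times N_2$.
\end{lemma}

\begin{proof}
By continuity we may assume that $S=\left(\begin{smallmatrix}S_{11}&S_{12}\\S_{21}&S_{22}\end{smallmatrix}\right)$ has norm less than one. For symmetric unitary matrices $D_1,D_2$, the Schur complement formula reads
\begin{gather*}
\det\big(1-S(D_1\oplus D_2)\big)=\det(1-S_{11}D_1)\,\det(1-S'D_2),\\
S':=S_{22}+S_{21}(D_1^{-1}-S_{11})^{-1}S_{12}.
\end{gather*}
The matrix $S'$ is symmetric and does not depend on $D_2$. Given a vector $y$, put $x=(D_1^{-1}-S_{11})^{-1}S_{12}y$. Then $S(x,y)=(D_1^{-1}x,S'y)$, which implies $|S'y|\leq|y|$. So $S'$ is a contraction, and so is $S_{11}$.

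Now let $D_j=\overline{k_jS_{N_j}k_j^{\mathsf T}}$, and average first over $k_2$ and then over $k_1$. This gives
\[
F_{N_1\times N_2}(S)\leq F_{N_1}(S_{11})\,F_{N_2}(S_{N_2})\leq F_{N_1}(S_{N_1})\,F_{N_2}(S_{N_2})=F_{N_1\times N_2}(S_{N_1\times N_2}).\qedhere
\]
\end{proof}

\subsection{Counting intersections}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Let $N$ be a product as in the theorem and put $\beta=\dim H_*(N;\Z_2)$. Each factor is monotone with minimal Maslov number at least two, and its Floer homology over $\Z_2$ is isomorphic to its singular homology \cite{Oh95}. Since $N_\C$ is K\"ahler--Einstein, the product is monotone too. By the K\"unneth formula, for every Hamiltonian diffeomorphism $\phi$,
\[
\#(\phi(N)\cap gN)\geq\beta
\]
for all $g\in G$ for which the intersection is transverse, hence for almost all $g$. For $\phi=\mathrm{id}$ equality holds for almost all $g$. Indeed, two generic copies of $\rp^n$ meet in $n+1$ points, and two generic copies of $\Sp^n$ meet in two points.

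By the Poincar\'e formula for homogeneous spaces \cite{How93} and Lemma~\ref{lem:planes}(a), there is a constant $C>0$ such that every closed Lagrangian $L$ satisfies
\[
\mathbb E_{g\in G}\,\#(L\cap gN)=C\int_LF_N(S_{T_xL})\,\dd\!\vol(x).
\]
Here $T_xL$ is moved to $o$ by any element of $G$. By Lemmas~\ref{lem:factors} and~\ref{lem:product}, $N$ is extremal. Applying the formula to $L=\phi(N)$ and to $L=N$ gives
\[
C\,F_N(S_N)\vol(\phi(N))\geq\beta=C\,F_N(S_N)\vol(N).\qedhere
\]
\end{proof}

\appendix
\section{List of symmetric $R$-spaces}\label{app}

The table records which symmetric $R$-spaces are Hamiltonian volume minimizing. The two undecided quadrics appear as $Q_{1,2}=\mathrm U(2)/\mathrm O(2)$ and $Q_{2,2}=\Gr_\R(2,4)$.

\begin{center}\small
\begin{tabular}{|l|c|l|}
\hline
$N$ & minimizing & reference\\
\hline\hline
Hermitian symmetric spaces & yes & Wirtinger's inequality\\
$\rp^n$ & yes & \cite{Oh90}\\
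$\Sp^n$ & yes & \cite{GMZ89,IST13}\\
$Q_{1,1}$ & yes & \cite{IOS03}\\
$\Gr_\Hq(p,p+q)$, $\op^2$ & yes & Theorem~\ref{thm:calibrated}\\
\hline
$Q_{p,q}$, $1\leq p\leq q$, $q\geq3$ & no & Theorem~\ref{thm:quadrics}\\
$\mathrm U(n)$, $n\geq2$ & no & Theorem~\ref{thm:unitary}\\
$\mathrm U(2n)/\mathrm{Sp}(n)$, $n\geq3$; $\mathrm U(1)\cdot E_6/F_4$ & no & Hamiltonian unstable \cite{AO03}\\
\hline
$\Gr_\R(p,p+q)$, $p,q\geq2$; $\mathrm U(n)/\mathrm O(n)$, $n\geq2$ & undecided & \\
$\mathrm{SO}(n)$, $n\geq5$; $\mathrm{Sp}(n)$, $n\geq2$ & undecided & \\
$\Gr_\Hq(2,4)/\Z_2$; $\mathrm{SU}(8)/\mathrm{Sp}(4)\cdot\Z_2$ & undecided & \\
\hline
\end{tabular}
\end{center}

\end{document}
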